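\documentclass{article}

\usepackage{amsmath,amssymb,amsthm,geometry,mathpazo,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\CC}{{\bf C}}
\renewcommand{\P}{{\bf P}}
\newcommand{\Gm}{{\bf G}_m}
\newcommand{\Sec}{{\bf V}}
\newcommand{\Hur}{\mathcal H}
\newcommand{\hHur}{\widehat{\mathcal H}}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
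\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf B}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\from}{\colon}
\newcommand{\id}[1]{\langle #1\rangle}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\disc}{disc}

\numberwithin{equation}{section}

\title{The Chow rings of the Hurwitz spaces of degree up to five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that the rational Chow ring of the simple Hurwitz space $\Hur_{d,g}$ is trivial for $d \leq 5$ and every genus $g$. We also show that the corresponding statement is false for every $d \geq 7$.
\end{abstract}

\section{Introduction}
Denote by $\Hur_{d,g}$ the space of simply branched covers of $\P^1$ of degree $d$ and genus $g$, up to automorphisms of the target. The Picard rank conjecture predicts that $\Hur_{d,g}$ has no non-zero rational divisor classes. Deopurkar and Patel proved it for $d \leq 5$ \cite[Theorem~A]{DP}. Our main result extends their theorem from divisors to cycles of every codimension. All Chow groups have rational coefficients.

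\begin{maintheorem}\label{thm:A}
  Let $d \leq 5$. Then $\CH^i(\Hur_{d,g}) = 0$ for all $i > 0$ and all $g \geq 2$.
\end{maintheorem}

This is classical for $d = 2$ and due to Patel and Vakil for $d = 3$ \cite{PV}. In degrees four and five, the closest earlier result is that of Canning and Larson \cite[Theorem~1.10]{CL2}. They prove the vanishing for $i < (g+3)/4 - 4$ if $d = 4$, and for $i < (g+4)/5 - 16$ if $d = 5$. For comparison, $\Hur_{d,g}$ has dimension $2g+2d-5$. In higher degree, the case $i = 1$ was proved by Mullane for $d > g-1$ \cite{Mu} and by Landesman and Levy for $g$ large in terms of $d$ \cite{LL}; see \cite{Ma, We} for improved bounds on $g$.

Behind Theorem~\ref{thm:A} is a statement about covers with arbitrary branching. Let $\hHur_{d,g}$ be the stack of all degree $d$ covers of genus zero curves by smooth curves of genus $g$ that do not factor non-trivially. The last condition is vacuous if $d$ is prime. Let $\alpha \from \mathcal C \to \mathcal P$ be the universal cover, and let $f$ and $\pi$ be the projections of $\mathcal C$ and $\mathcal P$ to $\hHur_{d,g}$. The \emph{tautological ring} is generated by the classes $f_*(c_1(\omega_f)^i \alpha^*c_1(\omega_\pi)^j)$.

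\begin{maintheorem}\label{thm:B}
  For $d = 3, 4, 5$ and all $g \geq 2$, every class in $\CH^*(\hHur_{d,g})$ is tautological.
\end{maintheorem}

For $d = 4, 5$, this was known in the ranges of codimension given above \cite{CL1}. The factoring covers of degree four must be omitted, since they support non-tautological classes in genus $12$ \cite[Remark~1.9]{CL2}.

Let us describe the proof. A cover of degree $3$, $4$, or $5$ is given by a section of a vector bundle $\cV$ on $\P^1$, built from the bundles in its Casnati--Ekedahl resolution. Where $H^1(\cV) = 0$, the Hurwitz stack is open in a vector bundle over a stack of bundles on $\P^1$, and its Chow ring is tautological. The bounds of Canning and Larson come from the codimension of the locus where $H^1(\cV) \neq 0$. We deal with the cycles on this locus in three steps.
\begin{enumerate}
\item We show that all cycles come from covers whose equations have a prescribed pattern of vanishing coefficients.
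\item We prove an exchange lemma, which replaces one pattern by another.
\item We connect every pattern that can occur to the empty pattern by a sequence of exchanges.
\end{enumerate}
The simplest exchanges are modeled on the blow-up relations that De Concini, Lusztig, and Procesi use to study subvarieties of flag varieties attached to prehomogeneous vector spaces \cite{DLP}. The list of patterns that cannot occur in degree five is Bhargava's \cite{Bh}.

Canning and Larson view their theorem as evidence for a version of the Picard rank conjecture in higher codimension. The strongest such version would be Theorem~\ref{thm:A} for all $d$. We show that it is false.

\begin{maintheorem}\label{thm:C}
  For every $d \geq 7$, there is a $g$ such that $\CH^*(\Hur_{d,g}) \neq \Q$. More precisely:
  \begin{enumerate}
  \item Smooth projective models of $\Hur_{7,36}$ and $\Hur_{8,21}$ carry non-zero holomorphic forms of top degree. The groups $\CH_0(\Hur_{7,36})$ and $\CH_0(\Hur_{8,21})$ are non-zero.
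  \item The groups $\CH^{53}(\Hur_{9,47})$ and $\CH^{53}(\Hur_{10,46})$ are non-zero.
  \item The group $\CH^{11}(\Hur_{d,12})$ is non-zero for all $d \geq 11$.
  \end{enumerate}
\end{maintheorem}

The forms in (1) come from the Maroni divisor and its analogue for a $14$-dimensional representation of $S_d$. Parts (2) and (3) adapt the doubling construction of Graber and Pandharipande \cite{GP} and van Zelm \cite{vZ}. Theorems~\ref{thm:A} and~\ref{thm:C} decide whether the Chow ring is trivial in all genera for every $d \neq 6$. We do not know the answer for $d = 6$, and we make no new claim about divisors for $d \geq 6$.

Theorems~\ref{thm:A} and~\ref{thm:B} follow from Proposition~\ref{prop:reduction} together with Propositions~\ref{prop:34} and~\ref{prop:5}. Theorem~\ref{thm:C} is proved in Section~\ref{sec:high}, which is independent of the rest.

\subsection{Notation}
We work over $\CC$, assume $g \geq 2$, and set $b = 2g+2d-2$. We regard Hurwitz spaces as stacks; their coarse spaces have the same Chow groups. As in \cite{DP}, a dagger indicates that the target $\P^1$ is framed, so that $\Hur_{d,g} = [\Hur_{d,g}^\dagger/\PGL_2]$.

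For a group $\sG$, we write $\Bun_\sG$ for the stack of $\sG$-bundles on $\P^1$ of a fixed degree. We tacitly replace it by an arbitrarily large open substack of finite type, which is a quotient stack. For a geometric point defined over a field $k$, we write $K = k(t)$. The \emph{generic value} of a section, or the \emph{generic fiber} of a sheaf, is its restriction to the generic point of $\P^1_k$.

\section{Preliminaries}

\subsection{Chow groups}
We use excision and the projective bundle formula freely, along with the following facts \cite{Fu, Kr}. Pushforward along a projective surjection is onto. Pullback along an affine bundle or a vector bundle stack is onto. The stack of extensions of one family of bundles on $\P^1$ by another is a vector bundle stack. In particular, if $\sP$ is a parabolic subgroup of a product of general linear groups and $\mathsf L$ is its Levi quotient, then $\Bun_\sP \to \Bun_{\mathsf L}$ is a composite of vector bundle stacks.

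Let $h$ be the class of a point of $\P^1$. The \emph{K\"unneth classes} of a bundle $E$ on $\P^1 \times T$ are the classes $x_i$, $y_i$ on $T$ defined by $c_i(E) = x_i + y_i h$. If $\sG$ is a product of general linear groups, then the ring $\CH^*(\Bun_\sG)$ is generated by the K\"unneth classes of the universal bundles \cite{La, CL1}.

\subsection{Spaces of sections}
Let $\pi \from \P^1 \times T \to T$ be the projection and $\cF$ a $T$-flat coherent sheaf on $\P^1 \times T$. Denote by $\Sec(\cF) \to T$ the space of sections, whose fiber over $\theta$ is $H^0(\cF_\theta)$. Tensor the sequence $0 \to O \to O(m)^{m+1} \to O(m+1)^m \to 0$ with $\cF$ and push forward. For $m \gg 0$, this exhibits $\Sec(\cF)$ as the kernel of a map of vector bundles $C^0(\cF) \to C^1(\cF)$.

Let $0 \to \cF' \to \cF \to \cF'' \to 0$ be an exact sequence of $T$-flat sheaves. Then $\Sec(\cF)$ is the zero locus of a section of $C^1(\cF')$ on the affine bundle $C^0(\cF) \times_{C^0(\cF'')} \Sec(\cF'')$ over $\Sec(\cF'')$. Flat pullback followed by the localized top Chern class defines the \emph{virtual pullback}
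\[ \CH_*(\Sec(\cF'')) \to \CH_{*+\chi(\cF')}(\Sec(\cF)).\]
This is a special case of the construction in \cite{Mn}. It is defined after any base change $Z \to \Sec(\cF'')$. It commutes with projective pushforward, flat pullback, and Chern classes, and it is compatible with composition of surjections. If $H^1(\cF'_\theta) = 0$ for all $\theta$, it is the flat pullback. Wherever the source and target are smooth and their dimensions differ by $\chi(\cF')$, it is the ordinary pullback. Taking $\cF'' = 0$ gives a virtual pullback from $T$ to $\Sec(\cF)$.

\subsection{The structure theorems}\label{sec:structure}
A cover $\alpha \from C \to \P^1$ has associated bundles
\[ E = (\alpha_*O_C/O_{\P^1})^\vee \quad\text{and}\quad F = \ker(\Sym^2 E \to \alpha_*\omega_\alpha^{2}),\]
where the map defining $F$ is onto. In the following table, $L$ is one-dimensional.
\[
\begin{array}{c|c|c|c|c}
  d & \sG & \dim A, \dim B & V & \text{bundles}\\
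  \hline
  3 & \GL(A) & 2 & \Hom(\Sym^3 A, \det A) & E^\vee\\
  4 & \GL(A) \times \GL(B) & 3,\ 2 & \Hom(\Sym^2 A \otimes B, \CC) & E^\vee,\ F\\
  5 & \GL(A) \times \GL(B) \times \GL(L) & 4,\ 5 & \Hom(A \otimes \wedge^2 B, L) & E^\vee,\ F^\vee,\ \det E^\vee
\end{array}
\]
Let $\sG_0 \subset \sG$ be the whole group for $d = 3$, the subgroup $\det_A \det_B = 1$ for $d = 4$, and the subgroup $\det_B = \det_A^2$, $\det_L = \det_A$ for $d = 5$. Then $\sG = \sG_0 \times \mathsf Z$, where $\mathsf Z$ is the central torus that acts trivially on $V$.

We use the theorems of Casnati and Ekedahl \cite{CE, Ca} in the functorial form of \cite[\S~3]{CL1}. They identify $\hHur^\dagger_{d,g}$ with an open substack of the stack of $\sG_0$-bundles on $\P^1$ with a section of the bundle $\cV$ associated to $V$. The last column of the table gives the bundle attached to a cover. Each fiber of $C$ spans the projective space of lines in $A$. It is cut out there by a binary cubic, by two conics, or by the five linearly independent $4 \times 4$ Pfaffians of a skew matrix of linear forms. In the last case, it is the locus where the matrix has rank at most two.

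It follows that
\begin{equation}\label{eqn:H}
  H = \hHur^\dagger_{d,g} \times B\mathsf Z
\end{equation}
is an open substack of the space $\Sec(\cV)$ over $\Bun_\sG$. It is smooth. Since $\deg \cV = b$ and $\dim V = \dim \sG_0$, its dimension exceeds that of $\Bun_\sG$ by $\chi(\cV)$. So the virtual pullback from $\Bun_\sG$ to $H$ is the ordinary pullback.

\begin{proposition}\label{prop:reduction}
  If $\CH^*(\Bun_\sG) \to \CH^*(H)$ is onto, then Theorems~\ref{thm:A} and~\ref{thm:B} hold for $(d,g)$.
\end{proposition}
\begin{proof}
  By hypothesis, $\CH^*(\hHur^\dagger_{d,g})$ is generated by the K\"unneth classes of $E$ and $F$. This ring is the quotient of $\CH^*(\hHur_{d,g})$ by the class $c_2$ pulled back from $B\PGL_2$. The class $c_2$ and the natural lifts of the K\"unneth classes are tautological \cite[\S~3]{CL1}. Theorem~\ref{thm:B} follows by induction on the codimension.

  Let $X \to \Hur^\dagger_{d,g}$ be the finite \'etale cover that orders the branch points, and let $h_i$ be the pullback of $h$ along the $i$th branch point $X \to \P^1$. The branch points are distinct, so $h_i + h_j = 0$ for $i \neq j$. Hence all $h_i$ vanish. On the universal cover over $X$, the ramification divisor $R$ is a disjoint union of $b$ sections. The square of the normal bundle of the $i$th section is the normal bundle of the $i$th branch section, which has class $2h_i$. Therefore $R^2 = 0$, $R \cdot \alpha^*h = 0$, and $\alpha_*R = bh$. Grothendieck--Riemann--Roch gives
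  \[ \ch(\alpha_*\omega_\alpha^m) = d + (m - \tfrac12) b h.\]
  So the K\"unneth classes of $E$ and $F$ of positive degree vanish on $X$, and $\CH^*(\Hur^\dagger_{d,g}) = \Q$. Finally, the finite cover $X/\PGL_2 \to \Hur_{d,g}$ lifts to $\Hur^\dagger_{d,g}$, by placing the first three branch points at $0, 1, \infty$. Hence $\CH^*(\Hur_{d,g})$ injects into $\CH^*(\Hur^\dagger_{d,g})$.
\end{proof}

\section{Linear families}\label{sec:linear}
In this section, $\sG$ is any product of general linear groups, with maximal torus and Borel subgroup $\sT \subset \sB$. Parabolic subgroups are assumed to contain $\sB$. Let $V$ be a representation of $\sG$, let $Y = \Sec(\cV)$ be the space of sections over $\Bun_\sG$, and let $H \subset Y$ be an open substack.

\subsection{Generators for the Chow group}
Let $U \subset V$ be a $\sB$-stable subspace. We call $U$ \emph{excluded} if no geometric point of $H$ has its generic value in $\sG(K) \cdot U(K)$. We say that a subsheaf of $\cV$ has \emph{type $U$} if its generic fiber is a $\sG(K)$-translate of $U(K)$. This is a closed condition on the Quot scheme, because the orbit of $U$ in the Grassmannian is a flag variety, and $\sG(K)$ is transitive on its $K$-points.

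\begin{definition}
  A \emph{linear family of type $U$} is a projective morphism $T \to \Bun_\sG$ together with a subsheaf $\cU \subset \cV$ on $\P^1 \times T$ that has $T$-flat quotient and is of type $U$ at every geometric point. It gives a map
  \[ \CH_*(T) \to \CH_*(\Sec(\cU)) \to \CH_*(Y) \to \CH_*(H)\]
  by virtual pullback, pushforward, and restriction. Let $N(U) \subset \CH_*(H)$ be the sum of the images over all linear families of type $U$.
\end{definition}

\begin{proposition}\label{prop:generators}
  The group $\CH_*(H)$ is the sum of the $N(U)$ with $U$ not excluded. The subgroup $N(V)$ is the image of the virtual pullback from $\Bun_\sG$.
\end{proposition}
\begin{proof}
  Stratify $\Bun_\sG$ by the isomorphism class of the bundle, and let $T^\circ$ be a stratum. Over $T^\circ$, let $\cU \subset \cV$ be the subbundle generated by global sections. Order the summands of the $\sG$-bundle by degree. Then $\cU$ is the sum of the weight spaces of non-negative degree, so it has type $U$ for a $\sB$-stable $U$. We have $H^0(\cU) = H^0(\cV)$ and $H^1(\cU) = 0$. Thus the part of $Y$ over $T^\circ$ is the vector bundle $\Sec(\cU)$, and all its classes are pulled back from $T^\circ$. If $U$ is excluded, this part misses $H$. Otherwise, extend these classes to the closure of $T^\circ$ in the relative Quot scheme, which is a linear family of type $U$. The first statement follows by excision.

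  If $\cU$ has type $V$, then $\pi_*(\cV/\cU)$ is a vector bundle on $T$, and $\Sec(\cU)$ is the zero locus of a section of it on $Y_T$. So the class defined by $\gamma \in \CH_*(T)$ is the virtual pullback of the image of $c_{\rm top}(\pi_*(\cV/\cU)) \cap \gamma$ in $\CH_*(\Bun_\sG)$.
\end{proof}

\subsection{The exchange lemma}
Let $W$ be a representation of a parabolic subgroup $\sP$ and $O \subset W$ a $\sP$-stable open subset. Let $\cS(\sP, W, O)$ be the stack of $\sP$-bundles with a section of the associated bundle $\cW$ whose generic value lies in $O$. It is open in $\Sec(\cW)$. We call the triple $(\sP, W, O)$ \emph{good} if the virtual pullback
\[ \CH_*(\Bun_\sP) \to \CH_*(\cS(\sP, W, O))\]
is onto, for every degree of the $\sP$-bundle.

If the orbits of $\sP$ in $O$ are open, then $\cS(\sP, W, O)$ is smooth of the expected dimension. Indeed, the obstructions lie in $H^1$ of the cokernel of the map from the adjoint bundle to $\cW$, and this cokernel is a torsion sheaf.

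\begin{lemma}[Exchange lemma]\label{lem:exchange}
  Let $\sP_0 \subset \sP$ be parabolic subgroups. Let $U'' \subset U_0 \subset U'$ be subspaces of $V$, where $U''$ and $U'$ are $\sP$-stable and $U_0$ is $\sP_0$-stable. Set $W = U'/U''$ and $W_0 = U_0/U''$. Let $O \subset W$ be open and $\sP$-stable. Assume the following.
  \begin{enumerate}
  \item If a $\sG(K)$-translate of the generic value of a point of $H$ lies in $U'$, then its image in $W$ lies in $O$.
  \item Every point of $O(K)$ has a $\sP(K)$-translate in $W_0$.
  \item The triple $(\sP_0, W_0, O \cap W_0)$ is good.
  \end{enumerate}
  Then $N(U) \subset N(U_0)$ for every $\sB$-stable $U$ with $U'' \subset U \subset U'$.
\end{lemma}
\begin{proof}
  By a \emph{$\sP$-flag} in a $\sG$-bundle, we mean a collection of subsheaves of its constituent vector bundles whose generic fibers form a flag of type $\sP$. The subsheaves need not be saturated or nested. A $\sP$-flag determines subspaces $U''_K \subset U'_K$ of the generic fiber of $\cV$.

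  Let $Q \to \Bun_\sG$ parametrize a $\sP$-flag and a subsheaf $\cU'' \subset \cV$ with generic fiber $U''_K$, all of fixed degrees. Incidence conditions on generic fibers are closed, since the sheaves involved are subbundles over an open set that meets every fiber. So $Q$ is closed in a product of Quot schemes, and is projective over $\Bun_\sG$. Let $\overline Z \subset \Sec(\cV/\cU'')$ be the closed locus where the generic value lies in $W$, and let $Z \subset \overline Z$ be the open locus where it lies in $O$. By (1), $Z$ and $\overline Z$ have the same preimage in $H_Q$. This preimage is therefore projective over $H$. Virtual pullback along $Y_Q \to \Sec(\cV/\cU'')$, followed by restriction and pushforward, gives
  \[ \Phi \from \CH_*(Z) \to \CH_*(H).\]
  We show that the images of the maps $\Phi$, for the various choices of degrees, lie in $N(U_0)$ and that their sum contains $N(U)$.

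  Suppose that $(T, \cU)$ is a linear family and that $T$ maps to $Q$, with $\cU'' \subset \cU$ and with the generic fibers of $\cU$ contained in $U'_K$. Then $\Sec(\cU/\cU'')$ maps projectively to $\overline Z$, and its preimage in $Y_T$ is $\Sec(\cU)$. For $\gamma \in \CH_*(T)$, let $z(\gamma) \in \CH_*(Z)$ be obtained by virtual pullback to $\Sec(\cU/\cU'')$, pushforward, and restriction. By the functoriality of virtual pullback,
  \begin{equation}\label{eqn:phi}
    \text{the class in $\CH_*(H)$ defined by $\gamma$ is } \Phi(z(\gamma)).
  \end{equation}
  Every geometric point of a linear family of type $U$ admits such a $\sP$-flag and such a subsheaf $\cU''$. These choices are parametrized by projective schemes over $T$, finitely many of which cover $T$. Every class on $T$ is pushed forward from them. So \eqref{eqn:phi} shows that $N(U)$ lies in the sum of the images of the maps $\Phi$.

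  It remains to prove that $\CH_*(Z)$ is spanned by the classes $z(\gamma)$ coming from linear families of type $U_0$. Let $Q_0 \to Q$ parametrize extensions of the $\sP$-flag to a $\sP_0$-flag. Let $Z_0 \subset Z \times_Q Q_0$ be the closed locus where the generic value lies in $W_0$. By (2), the map $Z_0 \to Z$ is surjective. Finitely many degrees suffice for this, so we may assume that it is projective. It is then enough to span $\CH_*(Z_0)$.

  Stratify $Q_0$ by the degrees of the saturations of the subsheaves in the flag, and let $Q^\circ$ be a stratum. A point of $Q^\circ$ is a $\sP_0$-bundle, together with subsheaves of prescribed finite colength in the members of its flag and in the bundle associated to $U''$. Each such subsheaf is reached by a chain of subsheaves of colength one. Each link of a chain is the choice of a point of $\P^1$ and a hyperplane in a fiber. We thus get a tower of projective bundles $T^\circ \to \Bun_{\sP_0}$ with a projective surjection $T^\circ \to Q^\circ$.

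  On $\P^1 \times T^\circ$, let $\cU_0 \subset \cV$ be the subbundle associated to $U_0$. The pullback of $Z_0$ to $T^\circ$ is, as a set, the open subset of $\Sec(\cU_0/\cU'')$ where the generic value lies in $O$. The kernel of $\cU_0/\cU'' \to \cW_0$ has finite support on every fiber. Hence this open subset is an affine bundle over
  \[ \cS(\sP_0, W_0, O \cap W_0) \times_{\Bun_{\sP_0}} T^\circ.\]
  By (3) and the projective bundle formula, all its classes are virtual pullbacks from $T^\circ$.

  Let $T$ be the closure of the image of $T^\circ$ in the Quot scheme of $\cV$ over $Q_0$, under the map given by $\cU_0$. It is a linear family of type $U_0$ whose subsheaf contains $\cU''$. Push a class on $T^\circ$ forward to its image, and extend it to $T$. The resulting classes on $Z_0$ are supported over the closure of $Q^\circ$, and their restrictions span the Chow group of the part of $Z_0$ over $Q^\circ$. By excision, such classes span $\CH_*(Z_0)$ as $Q^\circ$ varies. Their images in $\CH_*(Z)$ are of the form $z(\gamma)$, as required.
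\end{proof}

\subsection{Good triples}
We need three kinds of good triples.

\begin{lemma}\label{lem:graded}
  Let $W$ be a representation of $\sB$ with one-dimensional weight spaces. Let $\rho$ be a cocharacter of $\sT$ that is positive on the roots of $\sB$ and non-negative on the weights of $W$. Let $e_1, \dots, e_n$ be a basis of weight vectors for the fixed space of $\rho$, and let $W^\circ \subset W$ be the locus where the coefficients of all the $e_i$ are non-zero. If $\operatorname{Lie}(\sB) \cdot (e_1 + \dots + e_n) = W$, then $(\sB, W, W^\circ)$ is good.
\end{lemma}
\begin{proof}
  The hypothesis says that $e = \sum e_i$ has an open orbit. It also forces the weights of the $e_i$ to be independent. So $\rho$ contracts $W^\circ$ into $\sT \cdot e$, and $W^\circ = \sB \cdot e$. Hence $\cS = \cS(\sB, W, W^\circ)$ is smooth of the expected dimension.

  Rigidify a $\sB$-bundle by identifying its induced $\sT$-bundle with a fixed one and choosing a splitting over the divisor $m \cdot \infty$. For $m \gg 0$, the rigidified bundles form an affine space on which $\rho$ acts with positive weights. It is an iterated torsor under the groups $H^1(L_\beta(-m))$, where $L_\beta$ is the line bundle attached to a root $\beta$ of $\sB$. Let $X$ be the pullback of $\cS$ to this affine space. Then $X$ is a smooth quasi-affine variety, and $\cS$ is its quotient by an extension of $\sT$ by a unipotent group. So $\CH^*(\cS) = \CH^*_\sT(X)$.

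  The cocharacter $\rho$ contracts $X$ to its fixed locus $X_0 = \prod_i (H^0(L_i) \setminus 0)$, where $L_i$ is the line bundle attached to $e_i$. By Bia\l ynicki-Birula's theorem \cite{BB}, $X \to X_0$ is a $\sT$-equivariant fibration in affine spaces. Since $X_0$ is open in a representation, $\CH^*(B\sT)$ surjects onto $\CH^*_\sT(X_0)$, and hence onto $\CH^*_\sT(X)$.
\end{proof}

\begin{lemma}\label{lem:vector}
  Suppose that the Levi quotient of $\sP$ is the product of $\GL(W)$ and a torus, and that $\sP$ acts on $W$ through the first factor. Then $(\sP, W, W \setminus 0)$ is good.
\end{lemma}
\begin{proof}
  The unipotent radical contributes vector bundle stacks and the torus contributes factors of $B\Gm$. So we may assume that $\sP = \GL(W)$. Then $\cS$ parametrizes bundles $\cW$ of some rank $r$ and degree $\delta$ with a non-zero section $\sigma$. It is smooth of dimension $\delta + r - r^2$.

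  Let $\cS_k$ be the locus where the zero divisor $D$ of $\sigma$ has degree $k$. It is the stack of extensions
  \[ 0 \to O(D) \to \cW \to \cW' \to 0\]
  over $\Sym^k\P^1 \times \Bun_{\GL_{r-1}}$. So it is smooth and irreducible, of codimension $(r-1)k$ by Riemann--Roch. Its Chow ring is generated by classes from $\Sym^k \P^1$ and the K\"unneth classes of $\cW'$, or equivalently those of $\cW$. In other words, every class on $\cS_k$ is the pullback of a class $\gamma$ on $\Sym^k\P^1 \times \Bun_{\sP}$.

  On $\Sym^k \P^1 \times \cS$, the restriction $\sigma|_D$ is a section of a bundle of rank $rk$ pulled back from $\Sym^k\P^1 \times \Bun_{\sP}$. Its zero locus maps to $\bigcup_{j \geq k}\cS_j$. Over $\cS_k$, this map is bijective, so the zero locus has the expected dimension there. Multiply the localized top Chern class by $\gamma$ and push forward. We get a class on $\bigcup_{j \geq k} \cS_j$ that restricts to a positive multiple of $\gamma|_{\cS_k}$, and whose image in $\CH_*(\cS)$ is pulled back from $\Bun_\sP$. The lemma follows by excision.
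\end{proof}

\begin{corollary}\label{cor:move}
  Let $U'' \subset U'$ be $\sP$-stable, with $\sP$ and $W = U'/U''$ as in Lemma~\ref{lem:vector}. Suppose that $U''$ is excluded. Let $U_0/U''$ be the $\sB$-stable line in $W$. Then
  \[ N(U) \subset N(U') = N(U_0)\]
  for every $\sB$-stable $U$ between $U''$ and $U'$.
\end{corollary}
\begin{proof}
  Apply Lemma~\ref{lem:exchange} twice with $O = W \setminus 0$. First, take $\sP_0 = \sP$ and $W_0 = W$. This gives $N(U) \subset N(U')$ for all $U$. Second, take $\sP_0 = \sB$ and $W_0 = U_0/U''$. The stack $\cS(\sB, W_0, W_0 \setminus 0)$ is empty or open in a vector bundle over $\Bun_\sB$, so the triple is good. This gives $N(U') \subset N(U_0)$.
\end{proof}

\begin{lemma}\label{lem:pfaffian}
  Suppose that the Levi quotient of $\sP$ is the product of $\GL(B) \times \GL(L)$ and a torus, where $\dim B = 5$ and $\dim L = 1$. Let $W = \Hom(\wedge^2 B, L)$, and let $O$ be the set of forms of rank four. Then $(\sP, W, O)$ is good.
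\end{lemma}
\begin{proof}
  As before, assume that $\sP = \GL(B) \times \GL(L)$. We first prove the same statement for $\dim B = 4$. Apply the results of this section with $\sG = \sP$, with $V = W$, and with $H$ the stack of generically non-degenerate forms $(w_{ij})$. The subspaces $w_{12} = w_{13} = w_{14} = 0$ and $w_{12} = w_{13} = w_{23} = 0$ are excluded. So the $\sB$-stable subspaces that are not excluded all contain the first of these two, which we take as $U''$. Corollary~\ref{cor:move} with $U' = V$ and Proposition~\ref{prop:generators} give the statement.

  Now let $\dim B = 5$, and denote the associated bundles also by $B$ and $L$. The Pfaffians of a form $w$ give a non-zero map $\det B \otimes L^{-2} \to B$. Let $\cS_k \subset \cS$ be the locus where its zero divisor $D$ has degree $k$. On $\cS_k$, the kernel of $w$ is the line subbundle $B_1 = \det B \otimes L^{-2}(D)$, and $w$ is a generically non-degenerate form on $B' = B/B_1$ with Pfaffian divisor $D$. So $\cS_k$ is a stack of extensions over the stack of triples $(B_1, B', w)$. By the rank four case, it is smooth and irreducible, and its Chow ring is generated by the K\"unneth classes of $B$, $L$, and $B_1$. Its codimension is
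  \[ \chi(B_1^\vee \otimes {B'}^\vee \otimes L) - \chi(B_1^\vee \otimes B') = 4\deg L - 2 \deg B' = 2k.\]
  For a general point of $\cS_k$, the divisor $D$ is reduced, as one sees from a direct sum of two forms of rank two.

  Let $T \to \Bun_\sP$ be the tower, of relative dimension $5k$, that parametrizes chains
  \[ B = B^{(0)} \supset B^{(1)} \supset \dots \supset B^{(k)},\]
  where $B^{(i)}$ is the preimage of a hyperplane $\Pi_i$ in the fiber of $B^{(i-1)}$ at a point $t_i$. On $\cS \times_{\Bun_\sP} T$, impose the following conditions in turn. Given that $w$ maps $\wedge^2 B^{(i-1)}$ to $L(-t_1 - \dots - t_{i-1})$, require that this map vanish on $\wedge^2\Pi_i$. Then $w$ maps $\wedge^2B^{(i)}$ to $L(-t_1 - \dots - t_i)$, and we may continue. Each condition is the vanishing of a section of a rank six bundle pulled back from $T$. So the final locus $Z$ carries a localized top Chern class $\zeta$ of dimension $\dim \cS - k = \dim \cS_k + k$.

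  The Pfaffians of the last form show that $D \geq \sum t_i$ on $Z$. Hence $Z$ maps to $\bigcup_{j \geq k} \cS_j$, and $D = \sum t_i$ over $\cS_k$. In particular, the pullback to $Z$ of any class $\gamma$ on $\cS_k$ is the restriction of a class $\tilde\gamma$ on $T$. Over a general point of $\cS_k$, the form has rank two at each $t_i$, and $\Pi_i$ is any hyperplane containing its kernel. So the fiber of $Z$ consists of $k!$ copies of $(\P^1)^k$, and $Z$ has the expected dimension there.

  Let $\eta$ be a relatively ample class on $T$. The pushforward of $\tilde\gamma\, \eta^k \cap \zeta$ to $\bigcup_{j \geq k}\cS_j$ restricts to a positive multiple of $\gamma$ on $\cS_k$. Its image in $\CH_*(\cS)$ is pulled back from $\Bun_\sP$. We conclude by excision.
\end{proof}

\section{Degrees three and four}
We return to the group $\sG$ and the representation $V$ of \S~\ref{sec:structure}, with $H$ as in \eqref{eqn:H}. Let $\sB$ be the stabilizer of the standard flags $A_\bullet$ and $B_\bullet$. Since $C$ is connected, the Galois group of $K$ acts transitively on the $d$ points of the geometric generic fiber.

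\begin{proposition}\label{prop:34}
  For $d = 3, 4$, the pullback $\CH^*(\Bun_\sG) \to \CH^*(H)$ is onto.
\end{proposition}
\begin{proof}
  By Proposition~\ref{prop:generators}, we must show that $N(U) \subset N(V)$ if $U$ is not excluded. For $d = 3$, every proper $\sB$-stable subspace consists of cubics that vanish on $A_1$, and is therefore excluded.

  For $d = 4$, write the two conics as $\sum a_{ij}t_it_j$ and $\sum b_{ij}t_it_j$, where the first corresponds to $B_1$. The subspace $a_{11} = b_{11} = 0$ is excluded, since it gives a $K$-point of the generic fiber. The subspaces $a_{11} = a_{12} = a_{13} = 0$ and $a_{11} = a_{12} = a_{22} = 0$ are also excluded. Indeed, they give a singular conic defined over $K$. This splits the four points into two pairs in a Galois invariant way, so the cover factors. The remaining $\sB$-stable subspaces are
  \[ V, \qquad U_1 = \{a_{11} = 0\}, \qquad U_2 = \{a_{11} = a_{12} = 0\}.\]
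  Corollary~\ref{cor:move} with $U' = V$ and $U'' = \{a_{11} = b_{11} = 0\}$ gives $N(U_1) = N(V)$. With $U' = U_1$ and $U'' = \{a_{11} = a_{12} = a_{13} = 0\}$, it gives $N(U_2) = N(U_1)$.
\end{proof}

\section{Degree five}
An element of $V$ is a $5 \times 5$ skew matrix of linear forms on $A$, with entries
\[ L_{ij} = a_{ij}t_1 + b_{ij}t_2 + c_{ij}t_3 + d_{ij}t_4 \qquad (i < j).\]
Order the forty coordinates by declaring $x_{ij} \leq y_{i'j'}$ if $x \leq y$ alphabetically, $i \leq i'$, and $j \leq j'$. An \emph{ideal} is a downward closed set of coordinates, and $\id{\cdots}$ denotes the ideal generated by a list. The $\sB$-stable subspaces are the subspaces $V(I)$ on which the coordinates in an ideal $I$ vanish. We write $N(I)$ for $N(V(I))$.

Define the \emph{level} of the coefficient of $t_k$ in $L_{ij}$ to be $i+j+k-8$. The levels are the weights of a cocharacter $\rho$ that is positive on the roots of $\sB$. The coordinates of level zero are
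\[ a_{25},\ a_{34},\ b_{15},\ b_{24},\ c_{14},\ c_{23},\ d_{13}.\]
The thirteen coordinates of negative level form the ideal
\[ J = \id{a_{15}, a_{24}, b_{14}, b_{23}, c_{13}, d_{12}}.\]
Set $J' = J \setminus \{d_{12}\}$. The seven coordinates of level zero correspond to Bhargava's seven reducibility conditions \cite{Bh}. We need these in a slightly sharper form.

\begin{lemma}\label{lem:seven}
  Let $x$ be a coordinate of level zero. Then $V(\id{x})$ is excluded. Moreover, if $x \neq d_{13}$, then over an algebraically closed field every matrix in $V(\id x)$ has rank at most two at some non-zero point of $A_3$.
\end{lemma}
\begin{proof}
  We begin with the second statement. For $a_{25}$ and $a_{34}$, the matrix has rank at most two on $A_1$. For $b_{15}$, the first row vanishes on $A_2$, and we take a zero of the remaining Pfaffian. For $c_{14}$, the same argument applies to a two-dimensional subspace of $A_3$ on which $L_{15}$ vanishes. For $b_{24}$, take a zero of $L_{34}$ in $A_2$; the subspace $B_4$ is isotropic there. For $c_{23}$, take a point of $A_3$ where the $3 \times 2$ matrix $(L_{ij})_{i \leq 3 < j}$ drops rank.

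  The five points of the generic fiber of a cover are conjugate and span $A$. So none of them lies in a proper subspace defined over $K$. This excludes the six cases above. For $d_{13}$, one of the five Pfaffians is $L_{14}L_{23}$. It is non-zero, so each of the five points would again lie in a hyperplane defined over $K$.
\end{proof}

Every coordinate of positive level is greater than one of level zero. So if $V(I)$ is not excluded, then $I \subset J$. The next two propositions reduce all these ideals to $J$ and $J'$. In their proofs, we denote the basis vectors of $V$ by the names of the coordinates. The root vectors of $\sB$ act on the basis by substitutions, such as $a \to b$ or $2 \to 4$.

\begin{proposition}\label{prop:cubic}
  If $d_{12} \in I \subset J$, then $N(I) \subset N(J)$.
\end{proposition}
\begin{proof}
  We apply Lemma~\ref{lem:exchange} with $\sP$ the stabilizer of $B_2$, with $\sP_0 = \sB$, and with
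  \[ U' = V(\id{d_{12}}), \qquad U_0 = V(J), \qquad U'' = V(\id{d_{25}}).\]
  Then $W = \Hom(A \otimes B_2 \otimes B/B_2, L)$. Let $O$ be the open set of $w$ such that $w(-, x, y) \neq 0$ for all non-zero $x \in B_2$ and $y \in B/B_2$.

  We claim that $O \cap W_0$ is the set $W_0^\circ$ where the six coordinates of level zero are non-zero. Suppose that the level zero coefficient of $L_{ij}$ vanishes. The pairs of lines $x \subset B_i$ and $y \subset B_j/B_2$ form a product of projective spaces of dimension $i+j-4$. On it, $w(-,x,y) = 0$ amounts to $i+j-4$ bilinear equations, which have a solution. Conversely, let $i$ and $j$ be the largest indices that occur in $x$ and $y$. Then the coefficient of $t_{8-i-j}$ in $w(-,x,y)$ is a non-zero multiple of a coordinate of level zero. This proves the claim.

  Every point of $W(K)$ has a $\sP(K)$-translate in $W_0$. Indeed, choose any $B_1 \subset B_2$. Then choose in turn
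  \begin{gather*}
    A_1 \text{ with } a_{13} = a_{14} = a_{15} = 0, \qquad B_4 \text{ with } a_{23} = a_{24} = 0,\\
    A_2 \text{ with } b_{13} = b_{14} = 0, \qquad B_3 \text{ with } b_{23} = 0, \qquad A_3 \text{ with } c_{13} = 0.
  \end{gather*}
  Each choice is possible by linear algebra. This gives hypothesis (2). If the point comes from $H$, then the translate lies in $W_0^\circ$ by Lemma~\ref{lem:seven}. This gives (1).

  For (3), we use Lemma~\ref{lem:graded} with $e = a_{25} + b_{15} + b_{24} + c_{14} + c_{23} + d_{13}$. The six weights are independent, so $\operatorname{Lie}(\sT) \cdot e$ is the part of $W_0$ of level zero. The substitutions $a \to b$, $4 \to 5$, $b \to c$, $3 \to 4$, $c \to d$ send $e$ to
  \[ b_{25}, \quad b_{25} + c_{15}, \quad c_{15} + c_{24}, \quad c_{24} + d_{14}, \quad d_{14} + d_{23}.\]
  The substitutions $a \to c$, $3 \to 5$, $b \to d$, $a \to d$ send it to
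  \[ c_{25}, \quad c_{25} + d_{15}, \quad d_{15} + d_{24}, \quad d_{25}.\]
  These nine vectors span the part of positive level.
\end{proof}

\begin{proposition}\label{prop:net}
  If $I \subset J'$, then $N(I) \subset N(J')$.
\end{proposition}
\begin{proof}
  We apply Lemma~\ref{lem:exchange} with $\sP$ the stabilizer of $A_3$, with $\sP_0 = \sB$, and with
  \[ U' = V, \qquad U_0 = V(J'), \qquad U'' = V(\id{c_{45}}).\]
  Then $W = \Hom(A_3 \otimes \wedge^2 B, L)$ is the space of nets of skew forms. Let $O$ be the set of nets that have rank four at every non-zero point of $A_3$. Hypothesis (1) holds because a hyperplane defined over $K$ contains none of the five points.

  For (2), take a net in $O(K)$ and let the line $A_1 \subset A_3$ vary over $\P^2_K$. The kernel of the corresponding form is spanned by the Pfaffians, so it is a line subbundle $B_1 \cong O(-2)$. The induced map $(A_3/A_1) \otimes B_1 \to (B/B_1)^\vee$ is injective on every fiber, by the case $b_{15}$ of Lemma~\ref{lem:seven}. Its source has degree $-3$. So the annihilator of its image is a subbundle $B_3 \supset B_1$ of rank three and degree $-3$. The restriction of the form $A_1$ to $B_3/B_1$ is a section of
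  \[ A_1^\vee \otimes \det(B_3/B_1)^\vee \cong O(2).\]
  By Tsen's theorem, it vanishes at a $K$-point. At this point, all coordinates in $\id{a_{15}, a_{23}, c_{13}}$ vanish. By linear algebra, we can now choose $A_2$ with $b_{23} = 0$, then $B_4$ with $b_{14} = 0$, and then $B_2$ with $a_{24} = 0$. The resulting translate lies in $W_0$.

  By Lemma~\ref{lem:seven}, $O \cap W_0$ is an open subset of $W_0^\circ$. So (3) will follow from Lemma~\ref{lem:graded}, with $e = a_{25} + a_{34} + b_{15} + b_{24} + c_{14} + c_{23}$. Again the six weights are independent. The substitutions $3 \to 4$, $b \to c$, $1 \to 2$, $a \to b$, $2 \to 3$ send $e$ to
  \[ c_{24}, \quad c_{15} + c_{24}, \quad b_{25} + c_{24}, \quad b_{25} + b_{34}, \quad a_{35} + b_{34}.\]
  The substitutions $a \to c$, $2 \to 4$, $3 \to 5$, $1 \to 3$, $1 \to 4$, $2 \to 5$, $1 \to 5$ send it to
  \[ c_{25} + c_{34}, \quad a_{45} - c_{34}, \quad c_{25} - a_{45}, \quad b_{35} + c_{34}, \quad b_{45}, \quad -b_{45} - c_{35}, \quad -c_{45}.\]
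  These twelve vectors span the part of $W_0$ of positive level.
\end{proof}

\begin{proposition}\label{prop:5}
  For $d = 5$, the pullback $\CH^*(\Bun_\sG) \to \CH^*(H)$ is onto.
\end{proposition}
\begin{proof}
  By Propositions~\ref{prop:generators}, \ref{prop:cubic}, and~\ref{prop:net}, it suffices to show that $N(J)$ and $N(J')$ lie in $N(\emptyset)$.

  Each row of the table below contains an ideal $I'$ and a chain of coordinates, along which one index or the letter runs through $r$ consecutive values. The union $I''$ of $I'$ and the chain is an ideal. Both $I'$ and $I''$ are invariant under permutations of these $r$ values. So $V(I')$ and $V(I'')$ are stable under the parabolic subgroup generated by $\sB$ and the corresponding $\GL_r$, and their quotient is as in Lemma~\ref{lem:vector}. The chain ends in level zero, so $V(I'')$ is excluded. Corollary~\ref{cor:move} gives $N(I') = N(I_0)$, where $I_0$ is $I''$ without the last member of the chain.
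  \[
  \begin{array}{l|l|l}
    I' & \text{chain} & I_0\\
    \hline
    \id{a_{15}, b_{14}, b_{23}, c_{13}} & a_{24}, a_{34} & J'\\
    \id{a_{15}, b_{23}, c_{13}} & b_{14}, b_{15} & \id{a_{15}, b_{14}, b_{23}, c_{13}}\\
    \id{a_{15}, a_{23}, c_{13}} & b_{23}, c_{23} & \id{a_{15}, b_{23}, c_{13}}\\
    \id{a_{15}, a_{23}, c_{13}} & d_{12}, d_{13} & \id{a_{15}, a_{23}, c_{13}, d_{12}}\\
    \hline
    \id{a_{15}, a_{24}, b_{14}, b_{23}, d_{12}} & c_{13}, d_{13} & J\\
    \id{a_{15}, a_{24}, b_{14}, d_{12}} & b_{23}, b_{24} & \id{a_{15}, a_{24}, b_{14}, b_{23}, d_{12}}\\
    \id{a_{15}, a_{24}, b_{14}, d_{12}} & c_{13}, d_{13} & \id{a_{15}, a_{24}, b_{14}, c_{13}, d_{12}}\\
    \id{a_{15}, a_{24}, c_{13}, d_{12}} & b_{14}, c_{14} & \id{a_{15}, a_{24}, b_{14}, c_{13}, d_{12}}\\
    \id{a_{15}, a_{24}, d_{12}} & b_{13}, c_{13}, d_{13} & \id{a_{15}, a_{24}, c_{13}, d_{12}}\\
    \id{a_{15}, d_{12}} & a_{23}, a_{24}, a_{25} & \id{a_{15}, a_{24}, d_{12}}\\
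    \id{a_{15}, d_{12}} & b_{13}, c_{13}, d_{13} & \id{a_{15}, c_{13}, d_{12}}\\
    \id{a_{15}, c_{13}, d_{12}} & b_{14}, c_{14} & \id{a_{15}, b_{14}, c_{13}, d_{12}}\\
    \id{a_{15}, b_{14}, c_{13}} & d_{12}, d_{13} & \id{a_{15}, b_{14}, c_{13}, d_{12}}\\
    \id{a_{15}, b_{14}} & c_{12}, c_{13}, c_{14} & \id{a_{15}, b_{14}, c_{13}}\\
    \id{a_{15}} & b_{12}, b_{13}, b_{14}, b_{15} & \id{a_{15}, b_{14}}
  \end{array}
  \]
  The first four rows give $N(J') = N(\id{a_{15}, a_{23}, c_{13}, d_{12}})$, which lies in $N(J)$ by Proposition~\ref{prop:cubic}. The other rows give $N(J) = N(\id{a_{15}})$.

  Finally, apply Lemma~\ref{lem:exchange} with $\sP_0 = \sP$ the stabilizer of the flag $A_\bullet$, with $U' = U_0 = V$, and with $U'' = V(\id{a_{45}})$. Here $W = \Hom(A_1 \otimes \wedge^2B, L)$, and we let $O$ be the set of forms of rank four. Hypothesis (1) holds because the generic fiber has no $K$-point, (2) is trivial, and (3) is Lemma~\ref{lem:pfaffian}. We get $N(\id{a_{15}}) \subset N(\emptyset)$.
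\end{proof}

This completes the proof of Theorems~\ref{thm:A} and~\ref{thm:B}. They have the following consequence for the moduli space of curves.

\begin{corollary}
  Let $\mathcal D \subset \M_g$ be the closure of the locus of curves with a factoring degree four map to $\P^1$. Every class in $\CH^*(\M_g)$ supported on the curves of gonality at most five is the sum of a polynomial in the $\kappa$ classes and a class supported on $\mathcal D$.
\end{corollary}
\begin{proof}
  Let $\M_g^d$ be the locus of gonality at most $d$. Over $\M_g \setminus \M_g^{d-1}$, the stack of all degree $d$ covers maps properly onto $\M_g^d \setminus \M_g^{d-1}$. For $d = 3, 4, 5$, this map pushes tautological classes forward to polynomials in the $\kappa$ classes \cite[Theorem~1.7]{CL2}. Apply Theorem~\ref{thm:B} and excision for $d = 5, 4, 3$ in turn, and note that $\M_g^2 \subset \mathcal D$.
\end{proof}

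\section{Degree seven and higher}\label{sec:high}
Let $\cX$ be the stack of twisted $S_d$-covers that compactifies the space of simply branched covers with ordered branch points \cite{ACV}. It is a smooth and proper Deligne--Mumford stack with normal crossings boundary. The branch map $q \from \cX \to \Mb_{0,b}$ is quasi-finite, and it is \'etale over $\M_{0,b}$.

Let $\delta$ be the boundary of $\Mb_{0,b}$. For a boundary component $\Delta \subset \cX$, let $\delta_\Delta$ be the part of $q^*\delta$ supported on $\Delta$. Let $m = m_\Delta \leq b/2$ be the smaller of the numbers of branch points on the two sides of the node. With $\psi = q^*\sum \psi_i$, the standard formulas on $\Mb_{0,b}$ give
\begin{equation}\label{eqn:K}
  K_\cX + \sum_\Delta \Delta = \psi - \sum_\Delta \delta_\Delta \qquad\text{and}\qquad \psi = \sum_\Delta \frac{m(b-m)}{b-1}\,\delta_\Delta.
\end{equation}

\subsection{Two balanced bundles}
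Let $W$ be a representation of $S_d$ of dimension $r$, in which a transposition has a $(-1)$-eigenspace of dimension $a$. For a simply branched cover with Galois closure $p \from \widetilde C \to \P^1$, set
\[ \cE_W = (p_*O_{\widetilde C} \otimes W)^{S_d}.\]
It has rank $r$ and degree $-ab/2$. These bundles are studied in \cite{CVZ}. We call a bundle \emph{balanced} if it is a sum of copies of one line bundle.

We use two representations. The first is the standard representation $\mathrm{St}$, with $(r,a) = (d-1,1)$. To define the second, write $[ij] = x_i - x_j$. Let $M$ be the span of the products $[i_1i_2][i_3i_4][i_5i_6][i_7i_8]$ over all perfect matchings of $\{1, \dots, 8\}$. This is the irreducible representation of $S_8$ with partition $(4,4)$. It is self-dual, and its restriction to $S_7$ has partition $(4,3)$. Its character takes the values
\begin{equation}\label{eqn:character}
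  14,\ 4,\ -1,\ 2 \quad\text{on}\quad 1,\ (12),\ (123),\ (12)(34).
\end{equation}
In particular, $(r,a) = (14,5)$.

\begin{proposition}\label{prop:balanced}
  For a general cover in $\Hur_{7,36}$ or $\Hur_{8,21}$, the bundles $\cE_{\mathrm{St}}$ and $\cE_M$ are balanced.
\end{proposition}
\begin{proof}
  Set $n = b/2$, so that $n = 42$ for $d = 7$ and $n = 28$ for $d = 8$. Choose transpositions $\tau_1, \dots, \tau_n$ that generate $S_d$, and distinct points $t_1, \dots, t_n$. Consider covers with two branch points near $t_j$, both with monodromy $\tau_j$, and let these pairs collide. The local model $y^2 = t^2 - \epsilon$ shows that $\cE_W$ specializes to the sheaf of sections of $W \otimes O$ whose value at $t_j$ is $\tau_j$-invariant for all $j$. It suffices to make this sheaf balanced.

  Its slope is an integer $-e$. So it is balanced if and only if no non-zero $W$-valued polynomial of degree less than $e$ satisfies the conditions. This is the non-vanishing of a determinant that is polynomial in the $t_j$. To verify it, we may let some of the $t_j$ coincide. For $W = \mathrm{St}$, place $d-1$ generating transpositions at each of $e = n/(d-1)$ points. The polynomial must then vanish at $e$ points, so it is zero.

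  Now take $W = M^\vee$. For a set $T$ of three indices, let $M_T \subset M$ be the sum of the non-trivial isotypic components for the symmetric group $S_T$. By \eqref{eqn:character}, it has codimension four. It contains every matching with a pair inside $T$, and its elements vanish when the variables in $T$ are set to zero. Place two transpositions that generate $S_{T_j}$ at each of $n/2$ points $t_j$. The dual of the resulting sheaf, twisted by $O(-\sum t_j)$, is
  \begin{equation}\label{eqn:dual}
    \{ f \in M \otimes O \mid f(t_j) \in M_{T_j} \text{ for all } j\}.
  \end{equation}
  We must choose the triples $T_j$ so that this is balanced. Again, the $t_j$ may coincide.

  Let $v_1, \dots, v_6$ be distinct indices, and let $v_7, v_8$ be the remaining two. Denote by $\Pi(v_1, \dots, v_6)$ the intersection of the $M_T$ for $T = \{v_1,v_2,v_3\}$, $\{v_3,v_4,v_5\}$, and $\{v_5,v_6,v_1\}$. We claim that it is the plane spanned by
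  \[ [v_1v_2][v_3v_4][v_5v_6][v_7v_8] \quad\text{and}\quad [v_2v_3][v_4v_5][v_6v_1][v_7v_8].\]
  It contains these two elements. To bound its dimension, take $v_i = i$. The matchings
  \[ [34][61][25][78], \quad [34][61][27][58], \quad [35][61][27][48], \quad [34][51][27][68]\]
  lie in the last two of the three subspaces, and remain independent on setting $x_1 = x_2 = x_3 = 0$. By symmetry, $M$ surjects onto the sum of the three quotients $M/M_T$. The claim follows.

  Let $d = 8$. Set $\Pi = \Pi(1,2,6,3,4,7)$, $\Pi' = \Pi(2,3,6,4,5,7)$, and $T = \{6,7,8\}$. Put $y_i = x_1 \cdots x_5/x_i$. On setting $x_6 = x_7 = x_8 = 0$, the four generators of $\Pi$ and $\Pi'$ become, up to sign,
  \[ y_1 - y_2, \quad y_3 - y_4, \quad y_2 - y_3, \quad y_4 - y_5.\]
  Hence $M = \Pi \oplus \Pi' \oplus M_T$. Impose values in $\Pi$, $\Pi'$, and $M_T$ at three points. The resulting sheaf has degree $-28$, and no non-zero linear polynomial satisfies the conditions. So it is $O(-2)^{14}$. Its pullback under a general double cover $\P^1 \to \P^1$ is a balanced sheaf of the form \eqref{eqn:dual}, with $14$ triples that generate $S_8$.

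  Let $d = 7$. Set $\Pi = \Pi(1,2,3,4,6,5)$, with basis $f = [12][34][65][87]$ and $f' = [23][46][51][87]$. For a seventh root of unity $\zeta$, define linear forms on $M$ by
  \[ \phi_\zeta = \sum_{i \in \Z/7} \zeta^i \operatorname{coeff}(x_ix_{i+1}x_{i+2}x_8), \qquad \phi'_\zeta = \sum_{i \in \Z/7} \zeta^i \operatorname{coeff}(x_ix_{i+1}x_{i+3}x_8).\]
  Then $\phi_\zeta(f) = 0$. The values $\phi_\zeta(f')$ and $\phi'_\zeta(f)$ are non-zero, since only $x_3x_4x_5x_8$ contributes to the first and only $x_2x_3x_5x_8$ to the second. So $\Pi$ projects injectively to each of the seven eigenspaces of the cycle $(12\cdots7)$. Therefore $M$ is the direct sum of the seven translates $\Pi_1, \dots, \Pi_7$ of $\Pi$ under this cycle. Imposing values in $\Pi_1, \dots, \Pi_7$ at seven points gives $O(-6)^{14}$. This is a sheaf of the form \eqref{eqn:dual}, with $21$ triples that generate $S_7$.
\end{proof}

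\subsection{The class of the unbalanced locus}
We first describe the boundary components with $m = 2$. Let the two colliding branch points be $t = \pm u$, so that $u$ is a local equation of $\delta_\Delta$. Their monodromies generate $S_2$, $S_3$, or $S_2 \times S_2$. Near $t = 0$, the non-trivial part of the cover has the following form.
\[
\begin{array}{c|c|c|c}
  \text{group} & \text{equations} & z & \text{generators and their degrees}\\
  \hline
  S_2 & y^2 = t^2 - z & u^2 & y:\ 1\\
  S_3 & y^3 - 3zy = 2t & u^{2/3} & y,\ y^2:\ 1/3,\ 2/3\\
  S_2 \times S_2 & y_\pm^2 = t \pm z & u & y_+,\ y_-,\ y_+y_-:\ 1/2,\ 1/2,\ 1
\end{array}
\]
In each case the family extends over the $z$-disc, and so does the bundle $\cE_W$. With $\deg t = \deg u = 1$, it has a local basis of homogeneous sections, whose degrees we call $\mu_1, \dots, \mu_r$. A trivial summand of $W$ contributes the degree $0$. The last column lists the contributions of the sign character of $S_2$, the two-dimensional representation of $S_3$, and the three non-trivial characters of $S_2 \times S_2$. The sign character of $S_3$ occurs in neither $\mathrm{St}$ nor $M$. In all cases $\sum \mu_j = a$.

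For the standard representation, formulas like the following appear in \cite{GK, DP2}.

\begin{proposition}\label{prop:class}
  Let $(d,g) = (7,36)$ or $(8,21)$, and let $W = \mathrm{St}$ or $M$. There is an effective divisor $\Theta_W$ on $\cX$ with
  \[ \Theta_W = \frac{a(r-a)}{8r}\, \psi - \sum_\Delta h_W(\Delta)\, \delta_\Delta \quad\text{in } \CH^1(\cX),\]
  where $h_W(\Delta) \geq 0$. On the interior, $\Theta_W$ is pulled back from a divisor on $\Hur_{d,g}$. If $m_\Delta = 2$, then
  \[ h_W(\Delta) = \tfrac12\left(\textstyle\sum \mu_j^2 - a^2/r\right),\]
  and $\Theta_W$ is defined by an integral power of $z$ near a general point of $\Delta$.
\end{proposition}
\begin{proof}
  We may delete subsets of codimension two from $\cX$. So assume that the targets have at most one node. Contract the side with $m$ branch points, making a choice if $m = b/2$. We get a $\P^1$-bundle $\pi \from \Sigma \to \cX$, in which the branch sections collide along a locus $Z$ of codimension two. The bundle $\cE_W$ is defined away from $Z$, and it extends to a reflexive sheaf $\cE$ on $\Sigma$. This is locally free outside codimension three, so we may assume that it is a bundle.

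  Twist $\cE$ to have slope $-1$ on the fibers. By Proposition~\ref{prop:balanced}, its cohomology then vanishes on a general fiber. Let $\Theta_W$ be the divisor of the canonical section of the inverse determinant of cohomology. The two assertions about the equation of $\Theta_W$ hold because $\cE$ descends to $\Hur_{d,g}$ and to the $z$-disc, respectively. By Grothendieck--Riemann--Roch, $\Theta_W = \pi_* \disc(\cE)$, where
  \[ \disc = c_1^2/(2r) - \ch_2.\]

  On the universal Galois admissible cover, let $\cE' \subset W \otimes O$ be the sheaf of sections that are invariant under inertia along each ramification divisor. It is a vector bundle. Let $\sigma_1, \dots, \sigma_b$ be the disjoint branch sections of the universal nodal target. Then $\ch(\cE')$ is the pullback of $r - a\sum_i(1 - e^{-\sigma_i/2})$. So $\disc(\cE')$ is the pullback of $-\frac{a(r-a)}{8r}\sum \sigma_i^2$, whose pushforward to $\cX$ is $\frac{a(r-a)}{8r}\psi$.

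  Pull both bundles back to a smooth variety $\widetilde\Sigma$ that is proper and generically finite over $\Sigma$ and over the Galois cover. They agree away from the preimage of $Z$. So the difference $\disc(\cE') - \disc(\cE)$ is localized over $Z$. Pushing it forward and dividing by the degree gives the term $\sum h_W(\Delta)\delta_\Delta$.

  To compute the coefficients, restrict to a general complete curve mapping to $\cX$. Now $f \from \widetilde\Sigma \to \Sigma$ is a map of smooth projective surfaces. Fix $x \in Z$ and trivialize $\cE$ near $x$. Glue $\cE'$ near $f^{-1}(x)$ to the trivial bundle on the complement of $f^{-1}(x)$, obtaining a bundle $\cE''$. The contribution of $x$ is $\disc(\cE'')$. If it were negative, then Bogomolov's theorem \cite{Bo} would give a subsheaf that destabilizes $\cE''$ with respect to every big and nef class. This is impossible, as $\cE''$ is trivial on the preimage of a general hyperplane section of $\Sigma$. Hence $h_W(\Delta) \geq 0$.

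  Let $m = 2$, and use the homogeneous basis $s_1, \dots, s_r$ to trivialize $\cE$. Let $D$ be the exceptional divisor, defined by the ideal $(t,u)$. After enlarging $\widetilde \Sigma$, the divisors $\mu_jD$ are integral. The section $s_j$ vanishes along $\mu_jD$, so we get a map $\bigoplus O(\mu_jD) \to \cE''$. The determinant of the $s_j$ in $W \otimes O$ is a unit times $(t^2 - u^2)^{a/2}$, and $\sum \mu_j = a$. So this map is an isomorphism. Therefore
  \[ \disc(\cE'') = -\tfrac12\left(\textstyle\sum\mu_j^2 - a^2/r\right) D^2.\]
  On the family of nodal targets, $-D^2$ is the order of vanishing of $u$. This gives the stated value.
\end{proof}

\subsection{Canonical forms}
We use the following theorem of Wajnryb and Wi\'sniowska-Wajnryb \cite{WW}. For a simply branched cover of a disc, consider the braids that lift to homeomorphisms fixing the fiber over the base point. The group of these liftable braids is generated by powers of half-twists.

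\begin{proposition}\label{prop:form}
  Smooth projective models of $\Hur_{7,36}$ and $\Hur_{8,21}$ have non-zero holomorphic forms of top degree.
\end{proposition}
\begin{proof}
  Set $\Theta = \Theta_{\mathrm{St}} + \Theta_M$ and $h(\Delta) = h_{\mathrm{St}}(\Delta) + h_M(\Delta)$. We have $b = 84$ for $d = 7$ and $b = 56$ for $d = 8$. In both cases, summing over the two representations gives
  \[ \sum a = 6, \qquad \sum \frac{a^2}{r} = \frac{1}{d-1} + \frac{25}{14} = 2 - \frac4b, \qquad \sum \frac{a(r-a)}{8r} = 1 - \frac{b-1}{2b}.\]
  By \eqref{eqn:K} and Proposition~\ref{prop:class}, we get
  \begin{equation}\label{eqn:logK}
    K_\cX + \sum_\Delta \Delta = \Theta + \sum_\Delta c(\Delta)\,\delta_\Delta, \quad\text{where}\quad c(\Delta) = \frac{m(b-m)}{2b} - 1 + h(\Delta).
  \end{equation}
  If $m \geq 3$, then $c(\Delta) > 0$. If $m = 2$, then $c(\Delta) = \frac12\sum\mu_j^2 - 1$, where the $\mu_j$ are the degrees for $\mathrm{St} \oplus M$. By \eqref{eqn:character}, the non-zero degrees are as follows.
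  \[
  \begin{array}{c|c|c}
    \text{group} & \text{non-zero degrees} & c(\Delta)\\
    \hline
    S_2 & 1 \text{ (six times)} & 2\\
    S_3 & 1/3 \text{ and } 2/3 \text{ (six times each)} & 2/3\\
    S_2 \times S_2 & 1/2 \text{ (eight times)},\ 1 \text{ (twice)} & 1
  \end{array}
  \]
  In all three cases, $c(\Delta)\delta_\Delta$ is the divisor of $z$.

  For some $N > 0$, equation \eqref{eqn:logK} gives a logarithmic $N$-canonical form whose divisor is $N$ times the right hand side. Replace it by the product $\xi$ of its translates under $S_b$, and change $N$ accordingly. Then $\xi$ descends to $\Hur_{d,g}$, where its divisor is $N\Theta$. As a logarithmic form, it vanishes along every $\Delta$. If $m_\Delta = 2$, it is a unit times a power of $z^N$ near a general point of $\Delta$.

  The local $N$th roots of $\xi$ define a character of the fundamental group of the stack $\Hur_{d,g}$. We claim that it is trivial. Consider the space of framed covers that are unbranched at $\infty$, with the sheets over $\infty$ labeled. Its fundamental group is the group of liftable braids. It is a fiber bundle over $\Hur_{d,g}$, with connected fibers because the Galois closures are connected. So the liftable braids surject onto $\pi_1(\Hur_{d,g})$. A half-twist multiplies $u$ by $e^{\pi i}$. Its liftable powers are the multiples of $1$, $3$, or $2$ in the three cases, and the smallest one is a simple loop around $z = 0$. The roots of $\xi$ are single-valued around such a loop. The claim follows from \cite{WW}.

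  Thus $\xi = \eta^N$ for a canonical form $\eta$ on $\Hur_{d,g}$. On $\cX$, it is a logarithmic form that vanishes along every boundary component, so it is holomorphic. A rational form on a smooth projective variety is holomorphic if it becomes so on a smooth projective generically finite cover, as one sees by taking the trace. So $\eta$ extends to every smooth projective model of $\Hur_{d,g}$.
\end{proof}

\subsection{Non-trivial cycles}
The first lemma below is the argument of Bloch and Srinivas \cite{BS}.

\begin{lemma}\label{lem:BS}
  Let $X$ be a smooth projective variety of dimension $n > 0$ with a non-zero holomorphic $n$-form. Let $f \from S \to X$ be a dominant map from a smooth quasi-projective variety. Then every non-empty open subset of $X$ contains a point $x$ with $f^*[x] \neq 0$ in $\CH^n(S)$.
\end{lemma}
\begin{proof}
  Suppose not. By spreading out, the graph of $f$ has class zero on $(X \setminus D) \times S$ for some divisor $D$. Let $\overline S$ be a smooth compactification of $S$. The closure of the graph is then equivalent to the sum of a cycle on $D \times \overline S$ and a cycle on $X \times (\overline S \setminus S)$. Both induce the zero map $H^{n,0}(X) \to H^{n,0}(\overline S)$. But the graph induces $f^*$, which is injective.
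\end{proof}

Let $\partial \subset \cX$ be the smooth locally closed substack where the target has exactly one node.

\begin{lemma}\label{lem:specialize}
  If a class in $\CH^*(\cX)$ vanishes on the interior of $\cX$, then it vanishes on $\partial$.
\end{lemma}
\begin{proof}
  On the union of the interior and $\partial$, the class is pushed forward from $\partial$. So its restriction to $\partial$ is a multiple of the first Chern class of the normal bundle. On each component of $\partial$, a power of this bundle is pulled back from $\M_{0,m+1} \times \M_{0,b-m+1}$, which has trivial Picard group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
  Part (1) follows from Proposition~\ref{prop:form} and Lemma~\ref{lem:BS}, with $S$ a dense open subset of the Hurwitz space.

  For (2), let $d = 9$ or $10$, and let $g = 56-d$, so that $b = 110$. Choose $x \in \Hur_{8,21}$ with $[x] \neq 0$. Place one of its $56$ branch points at $\infty$, with monodromy $(12)$. Let the others be $t_1, \dots, t_{55}$, with monodromies $\tau_i \in S_8 \subset S_d$. Let $\gamma = (3\ 9)$ if $d = 9$, and $\gamma = (3\ 9)(4\ 10)$ if $d = 10$. For small $\epsilon$, take the degree $d$ cover of the $w$-line with monodromy $\tau_i$ at $1 + \epsilon t_i$, monodromy $\gamma$ at $0$, and monodromy $\gamma \cdot (12)$ at $\infty$. The last two are involutions. So the normalized pullback under $w = t^2$ is simply branched at $110$ points. It is connected, since the $\tau_i$ and $\gamma\tau_i\gamma$ generate $S_d$.

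  Moving the $55$ points of the $w$-line gives a $54$-dimensional family of such pullbacks. Let $Z \subset \Hur_{d,g}$ be its closure, which has codimension $53$. Let $\overline Z$ be the closure of its preimage in $\cX$. As $\epsilon \to 0$, our covers tend to a point $p \in \overline Z \cap \partial$. On each side of the node, $p$ is the cover $x$ together with $d-8$ trivial sheets.

  Let $S$ be the connected component through $p$ of the locus in $\partial$ where the pointed curve on the first side is fixed. It is smooth of dimension $53$, and the cover on the first side is constant along it. The non-trivial part of the cover on the second side gives a proper quasi-finite map from $S$ to the coarse space of $\Hur_{8,21}$. Every cover in $\overline Z$ has an automorphism that permutes the branch points by an involution without fixed points. On $S$, it must exchange the two sides, because $55$ is odd. So $\overline Z \cap S$ is finite, non-empty, and lies over $x$. Hence $[\overline Z]|_S$ pushes forward to a positive multiple of $[x]$. By Lemma~\ref{lem:specialize}, $[Z] \neq 0$.

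  For (3), let $d \geq 11$. Let $S$ parametrize $(C, p_1, \dots, p_{11}) \in \M_{1,11}$ with a function that has polar divisor $(d-10)p_1 + p_2 + \dots + p_{11}$ and is simply branched over $\CC$. Without the last condition, these data form an open subset of a vector bundle of rank $d$ over $\M_{1,11}$. This open subset maps quasi-finitely, hence dominantly, to the space of branch divisors in $\CC$, which have degree $d+11$. So $S$ is a non-empty smooth variety, and $f \from S \to \M_{1,11}$ is dominant. The cusp form of weight $12$ gives a holomorphic $11$-form on a smooth projective model of $\M_{1,11}$ (see \cite{GP}). By Lemma~\ref{lem:BS}, there is a point $x = f(s)$ with $f^*[x] \neq 0$.

  Glue the cover $s$ to a varying cover in $S$ along the eleven poles. This gives admissible covers of degree $d$ and genus $12$. They lift to a map $S' \to \partial$, where $S'$ is a smooth variety that is proper and generically finite over $S$. Note that $\CH^*(S)$ injects into $\CH^*(S')$. Let $\beta \in \CH^{11}(\Mb_{12})$ be the class of the closure of the bielliptic locus. By \cite[Lemma~7]{vZ}, its pullback under the gluing map $\M_{1,11} \times \M_{1,11} \to \Mb_{12}$ is a positive multiple of the diagonal. So its pullback along $S' \to \partial \to \Mb_{12}$ is a positive multiple of the pullback of $f^*[x]$, which is non-zero. By Lemma~\ref{lem:specialize}, the pullback of $\beta$ to $\Hur_{d,12}$ is non-zero.
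\end{proof}

\end{document}
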